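\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\A}{{\mathbb A}}
\newcommand{\BB}{{\mathbb B}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\calG}{{\mathcal G}}
\newcommand{\calH}{{\mathcal H}}
\newcommand{\calQ}{{\mathcal Q}}
\newcommand{\calS}{{\mathcal S}}
\newcommand{\cc}{{\mathfrak c}}
\newcommand{\dd}{{\mathfrak d}}
\newcommand{\qq}{{\mathfrak q}}
\newcommand{\norm}{{\mathbf N}}
\newcommand{\Qab}{\Q^{\operatorname{ab}}}
\newcommand{\tors}{{\operatorname{tors}}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
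\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\begin{document}
\title[Undecidability of Abelian Extensions of $\Q$]{Definability of the Integers and Undecidability in the Maximal Abelian Extension of $\Q$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the first-order theory of the field $\Qab$ is undecidable. More precisely, if $F$ is any abelian extension of $\Q$, of finite or infinite degree, then both $\Z$ and the ring of integers of $F$ are first-order definable in $F$ without parameters. It follows that every subring of $\Qab$ is undecidable. The main step is a Diophantine condition which bounds the order of an element at all the primes above a rational prime, and whose shape does not depend on the degree of the element. It comes from quadratic twists of one elliptic curve with a rational $3$-isogeny. The results are unconditional.
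\end{abstract}

\maketitle

\section{Introduction}

The decision problem for a field $F$ asks for an algorithm which determines whether a given first-order sentence in the language of rings is true in $F$. Julia Robinson showed that there is no such algorithm for $\Q$ \cite{Rob49} or for any number field \cite{Rob59}. She did this by defining $\Z$ in these fields, in the following sense.

\begin{definition}
Let $R$ be a commutative ring. A subset of $R^m$ is {\em definable} if it is the set of tuples satisfying a first-order formula in the language of rings. Parameters from $R$ are allowed unless we say otherwise. The set is {\em Diophantine} if it is a projection of the solution set of a finite system of polynomial equations.
\end{definition}

Among the infinite algebraic extensions of $\Q$ there are both decidable and undecidable fields. One of the best known open cases is the maximal abelian extension $\Qab$, the field generated by all roots of unity. (See the survey \cite{Koe}.)

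\begin{question}\label{q:main}
Is the first-order theory of $\Qab$ decidable? Is its ring of integers definable in it?
\end{question}

Videla \cite{Vid} proved that the cyclotomic towers built on finitely many primes are undecidable. Fukuzaki \cite{Fuk} defined the ring of integers in further infinite extensions. Shlapentokh \cite{Shl} extended these methods to her class of $q$-bounded fields, and defined $\Z$ in every abelian extension of $\Q$ in which only finitely many primes ramify. These papers detect poles by means of norm equations, and they need the local degrees of the field not to be divisible by arbitrarily high powers of some prime $q$. No such prime exists for $\Qab$. In fact the Brauer group of every finite extension of $\Qab$ is zero, so the norm equations in question always have solutions.

More is known for rings of integers. Mazur, Rubin and Shlapentokh \cite{MRS26} recently proved that the ring of integers of every abelian extension of $\Q$ is undecidable. This does not settle the problem for the field unless the ring can be defined in it.

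In this paper we answer both parts of Question~\ref{q:main}.

\begin{theorem}\label{t:main}
Let $F$ be any abelian extension of $\Q$. Then $\Z$ and the ring of integers $\OO_F$ are definable in $F$ without parameters. In particular, the first-order theory of $F$ is undecidable. This applies to $F=\Qab$.
\end{theorem}

A domain interprets its field of fractions, so we obtain the following extension of the undecidability theorem of \cite{MRS26}.

\begin{corollary}
Let $R$ be any subring of $\Qab$ containing $1$. Then $\Z$ is definable in $R$ without parameters, and the first-order theory of $R$ is undecidable.
\end{corollary}

Most of the work goes into finding a replacement for the norm equations. To state the result we need one more definition.

\begin{definition}\label{d:adapted}
Let $F\subseteq\Qab$ and let $p$ be a rational prime. Put
\[
\OO_{F,(p)}=\{c\in F: v(c)\ge0\text{ for every valuation $v$ of $F$ above }p\}.
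\]
A real element $\pi\in\OO_F$ is {\em adapted to $p$} if, for every valuation $v$ of $F$ above $p$,
\[
0<v(\pi)\le v(p)\qquad\text{and}\qquad v(\pi)\notin 3v(F^\times).
\]
\end{definition}

Adapted elements exist for every $p\neq3$ (Lemma~\ref{l:adapted}). Let $k$ be the field of $(4\cdot3\cdot37\cdot101)$-th roots of unity.

\begin{theorem}\label{t:local}
There is a system of polynomial equations over $k$, with two parameters $\pi$ and $p$, which has the following property. If $k\subseteq F\subseteq\Qab$, if $p\ne3,37$ is a prime, and if $\pi$ is adapted to $p$, then the system is a Diophantine definition over $F$ of the set
\[
\{c\in F: v(\pi c^3)>0\text{ for every valuation $v$ of $F$ above }p\}.
\]
\end{theorem}

The closest precedent for Theorem~\ref{t:local} is the Diophantine condition excluding poles of odd order, which was proposed by Pheidas \cite{Phe} and is central to the recent work on Hilbert's Tenth Problem over $\Q$ by OpenAI \cite{OAI} and by Bhargava and Burungale \cite{BB1}. From that work we take the principle that a genus one curve can impose a local condition, while its rational points are supplied by twists of positive rank. The version for number fields used in \cite{BB2} applies a condition to the coefficients of a norm polynomial, so it depends on the degree of the field. For $\Qab$ we need one formula for all degrees. We do not determine whether the existential theory of $\Qab$ is decidable.

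\subsection{Overview of proof}

One step of our proof resembles an idea of Eisentr\"ager, Everest and Shlapentokh \cite{EES}. Following Poonen \cite{Poo}, they use an elliptic curve of rank one to study rings in which infinitely many primes are inverted. Their key observation is that the divisibility of a single point controls the number of primitive divisors in the whole sequence attached to it: if $P$ is divisible by $p^{t-1}$, then the large terms of index prime to $p$ have at least $t$ primitive divisors.

In our proof a similar link runs in the opposite direction, and for a different sequence. The multiples of $P$ correspond to Heegner points indexed by squarefree ideals of a real abelian number field $L$. Primitive divisors correspond to primitive points, that is, points of infinite order which first appear over a given quadratic extension. If a $t$-dimensional space of suitable quadratic characters carries no primitive point, then the first Heegner point is divisible by $2^t$. Hence $t$ is bounded, and very many twists of our curve have positive rank over $L$.

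A $3$-isogeny turns points on these twists into binary cubic forms. The forms lie in a Diophantine set $\calS$ which contains no Eisenstein form at any good prime. We cannot tell whether a given form is in $\calS$. However, $\calS$ contains a proportion $\gg(\log H)^{-2/5}$ of the integral points of size $H$ on a suitable line. Because $2/5<1/2$, an expression in four of these points takes as its values all the small multiples of an integer of size $H^{o(1)}$. An approximation argument then reaches every element of $\OO_L$. All the constants depend on $L$, but the number of variables does not.

Theorem~\ref{t:local} yields a definable ring between $\OO_F$ and $\OO_F[1/111]$. A Pell equation over this ring gives a definable family of arbitrarily large finite sets, and from these we define $\Z$.

Section~\ref{s:prelim} fixes notation and states the main results that we quote. Primitive points are treated in Section~\ref{s:primitive} and cubic forms in Section~\ref{s:cubic}. Section~\ref{s:sums} contains the additive lemma. We prove Theorem~\ref{t:local} in Section~\ref{s:bounded} and Theorem~\ref{t:main} in Section~\ref{s:integers}.

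\section{Preliminary Matters}\label{s:prelim}

\subsection{Notation}
\begin{itemize}
\item Valuations are nontrivial, additive and real valued. We write $i=\sqrt{-1}$.
\item For $F\subseteq\Qab$, let $F^+$ be its maximal real subfield.
\item For an algebraic number $a$, let $\|a\|$ be the largest absolute value of a conjugate of $a$.
\item Let $L$ be a number field with $k^+\subseteq L\subset(\Qab)^+$, and let $n=[L:\Q]$. We identify $\OO_L$ with $\Z^n$ by a fixed integral basis. The norm of an ideal $\cc$ is $\norm\cc$.
\item Constants implied by $\ll$ and $O(\cdot)$ may depend on $L$, and on the elements $\pi$ and $c$ once these have been fixed.
\item A quadratic character of $L$ is a character of $\Gal(\overline L/L)$ of order at most $2$. We also regard it as an idele class character. The twist of an elliptic curve $A$ by $\chi$ is $A^\chi$.
\item Let $E$ be the elliptic curve $y^2+4xy+y=x^3$.
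\item Let $\phi\colon E\to E'$ be the isogeny over $\Q$ whose kernel is generated by the point $(0,0)$ of order $3$. Let $\hat\phi$ be its dual. We fix a Weierstrass equation for $E'$.
\end{itemize}

The curve $E$ has discriminant $37$ and $c_4=160$. So it has multiplicative reduction at $37$ and good reduction elsewhere. It is modular over $\Q$ \cite{Wil}, and hence over $L$ by cyclic base change \cite{Lan}.

The reciprocals of the $x$-coordinates of the points of order $2$ on $E$ are the roots of $z^3+8z^2+16z+4$. This cubic is irreducible, and its discriminant is $37$ times a square. Since $L/\Q$ is abelian and $\sqrt{37}\in L$, we get
\begin{equation}\label{e:C3}
\Gal(L(E[2])/L)\simeq\Z/3\Z.
\end{equation}
Also, every residue field of $L$ has at least $100$ elements. Indeed $L$ contains the real subfield of the $101$-st cyclotomic field, so the size of each residue field is $0$ or $\pm1$ modulo $101$.

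\begin{lemma}\label{l:adapted}
For every $F\subseteq\Qab$ and every prime $p\ne3$ there is an element adapted to $p$.
\end{lemma}

\begin{proof}
The inertia group of $F/\Q$ at $p$ is a quotient of $\Z_p^\times$, so its $3$-part is finite. As $[F:F^+]\le2$, there is a number field $F_1\subseteq F^+$ whose ramification index at $p$ accounts for all of this $3$-part. Take $\pi\in\OO_{F_1}$ of order exactly $1$ at each prime of $F_1$ above $p$. Its order at any prime above $p$ of any larger number field in $F$ is prime to $3$.
\end{proof}

\subsection{Nonvanishing and Heegner points}
We need two theorems on modular elliptic curves. The first is a case of \cite[Theorem B]{FH}.

\begin{theorem}[Friedberg--Hoffstein]\label{t:FH}
Let $\Sigma$ be a finite set of places of $L$ containing the real places and the places above $37$. Let $\chi_0$ be a quadratic character of $L$. There is a quadratic character $\chi$ with the same local components as $\chi_0$ on $\Sigma$ such that the $L$-function of $E^\chi/L$ has order $0$ or $1$ at $s=1$, according as the root number of $E^{\chi_0}/L$ is $1$ or $-1$.
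\end{theorem}

Here the root number of $E^\chi/L$ depends only on the components of $\chi$ on $\Sigma$. The second theorem follows from the Gross--Zagier formula of \cite[Theorems 1.2 and 1.3]{YZZ} for the trivial character, together with the description of CM points and modular parametrizations in \cite[Chapter 3]{YZZ}. We write $\A_{K,f}$ for the finite adeles of $K$.

\begin{theorem}[Yuan--Zhang--Zhang]\label{t:YZZ}
Let $A/L$ be a modular elliptic curve and $K/L$ a totally imaginary quadratic extension. Suppose that the $L$-function of $A/K$ has a simple zero at $s=1$. Then there are a quaternion algebra $\BB_f$ over $\A_{L,f}$ containing $\A_{K,f}$, a tower of Shimura curves $X=\varprojlim X_U$ over $L$ with a right action of $\BB_f^\times$, a point $P\in X(K^{\operatorname{ab}})$, a compact open subgroup $U\subset\BB_f^\times$, and an $L$-morphism $\rho\colon X\to X_U\to A$ with the following properties.
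\begin{enumerate}
\item The Artin symbol of $t\in\A_{K,f}^\times$, suitably normalized, sends $P$ to $Pt$.
\item The map $\rho$ is invariant under $\A_{L,f}^\times$. For all but finitely many primes $\qq$ of $L$ we have $T_\qq\rho=a_\qq\rho$ modulo torsion, where $T_\qq$ is the Hecke operator and $a_\qq$ is the trace of Frobenius of $A$.
\item The trace of $\rho(P)$ down to $K$ has infinite order.
\end{enumerate}
\end{theorem}

In \cite{YZZ} the parametrizations are tensored with $\Q$. We have multiplied by a nonzero integer so that $\rho$ is a morphism and is exactly invariant under the center, which acts on $X_U$ through a finite group.

\section{Primitive Points}\label{s:primitive}

In this section we show that the twists of $E$ of positive rank meet every coset of a finite subgroup in a large group of twists. Arguments which compare Heegner points over genus fields modulo powers of $2$ appear in the work of Tian \cite{Tia}. Related methods for propagating nonvanishing through a family of twists over $\Q$ are due to Kriz and Li \cite{KL} and to Kriz and Nordentoft \cite{KN}.

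\begin{proposition}\label{p:twists}
There are a set $\calQ$ of primes of $L$, of density $2/3$ and containing no prime above $2$, and a finite set $\Psi$ of quadratic characters of $L$, with the following property. If $\chi$ is a quadratic character which is unramified at all finite primes outside $\calQ$, then $E^{\chi\psi}(L)$ is infinite for some $\psi\in\Psi$.
\end{proposition}

We begin by choosing a curve of analytic rank one. Quadratic characters can be prescribed at finitely many places. Fix a prime of $L$ above $37$. Changing the component of $\chi_0$ there from the trivial character to the nontrivial unramified one, and keeping the other components on $\Sigma$, changes the root number of $E^{\chi_0}$. So Theorem~\ref{t:FH} provides two characters $\tau$ and $\tau'$ as follows. The first is trivial at all real places, and the $L$-function of $E^\tau$ does not vanish at $1$. The second is nontrivial at all real places, and the $L$-function of $E^{\tau'}$ has a simple zero at $1$. Put $A=E^\tau$ and let $K/L$ be the extension cut out by $\tau\tau'$. Theorem~\ref{t:YZZ} applies to $A$ and $K$.

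Let $\calQ$ be the set of primes $\qq$ whose Frobenius has order $3$ on $A[2]=E[2]$. By \eqref{e:C3} it has density $2/3$. After removing finitely many primes we may assume the following for each $\qq\in\calQ$: it is odd and unramified in $K$; the curve $A$ has good reduction at $\qq$; the Hecke relation holds at $\qq$; and $U=U_\qq U^\qq$ with $\OO_{K,\qq}^\times\subset U_\qq\simeq\GL_2(\OO_{L,\qq})$. An element of order $3$ in $\GL_2(\F_2)$ has trace $1$, so $a_\qq$ is odd for $\qq\in\calQ$.

For $\qq\in\calQ$, consider the $\norm\qq+1$ cosets $gU_\qq$ which define $T_\qq$. They correspond to the sublattices of index $\norm\qq$ in $\OO_{K,\qq}$. Exactly $e_\qq$ of these are represented by elements of $K_\qq^\times$, where $e_\qq=2$ if $\qq$ splits in $K$ and $e_\qq=0$ otherwise. The others are permuted simply transitively by
\[
\Delta_\qq=\OO_{K,\qq}^\times/(\OO_{L,\qq}+\qq\OO_{K,\qq})^\times .
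\]
Let $g_\qq$ represent one of the latter. For a squarefree product $\cc$ of primes of $\calQ$ put
\[
g_\cc=\prod_{\qq\mid\cc}g_\qq,\qquad \Delta_\cc=\prod_{\qq\mid\cc}\Delta_\qq,\qquad y_\cc=\rho(Pg_\cc).
\]
Then $y_\cc\in A(K[\cc])$, where $K[\cc]$ is the class field of $K$ for the group
\[
K^\times\A_{L,f}^\times\,(\A_{K,f}^\times\cap g_\cc Ug_\cc^{-1}).
\]
The group $\Gal(K[\cc]/K[1])$ is a quotient of $\Delta_\cc$. The point $y_K=\Tr_{K[1]/K}\,y_1$ has infinite order. The next lemma is the usual norm relation.

\begin{lemma}\label{l:norm}
For each $\cc$ there are a positive integer $u$ and an odd integer $m$ such that
\[
u\Tr_{K[\cc]/K}\,y_\cc\equiv my_K\pmod{A(K)_\tors}.
\]
\end{lemma}

\begin{proof}
For $g\in\BB_f^\times$, let $\langle g\rangle\in A(K)\otimes\Q$ be the average of the conjugates of $\rho(Pg)$ over $K$. By Theorem~\ref{t:YZZ}(1), $\langle tg\rangle=\langle g\rangle$ for $t\in\A_{K,f}^\times$. So for $\qq\nmid\cc$ the Hecke relation at $Pg_\cc$ gives
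\[
a_\qq\langle g_\cc\rangle=\#\Delta_\qq\,\langle g_{\cc\qq}\rangle+e_\qq\langle g_\cc\rangle.
\]
By induction, $\#\Delta_\cc\,\langle g_\cc\rangle=m\langle1\rangle$ with $m=\prod_{\qq\mid\cc}(a_\qq-e_\qq)$, which is odd. Multiply by $[K[1]:K]$ and take $u=\#\Delta_\cc/[K[\cc]:K[1]]$.
\end{proof}

Let $\calG$ be the $\F_2$-vector space of quadratic characters of $L$ unramified at all finite primes outside $\calQ$. We say that a nontrivial $\chi\in\calG$ {\em has a primitive point} if $A^\chi(K)$ is infinite.

\begin{lemma}\label{l:divisible}
Let $V\subseteq\calG$ be a subspace of finite dimension $t$ in which no nontrivial character has a primitive point. Then $y_K\in2^tA(K)+A(K)_\tors$.
\end{lemma}

\begin{proof}
Since $A^{\tau\tau'}(K)\simeq A(K)$ is infinite, $\tau\tau'\notin V$. Hence the extension $K_V$ of $K$ cut out by $V$ has degree $2^t$. Let $\cc$ be the product of the finite primes at which some element of $V$ ramifies. For $\chi\in V$, the character $\chi\circ N_{K/L}$ is trivial on $\A_{L,f}^\times$ and on the local units away from $\cc$. For $\qq\mid\cc$ it is also trivial on $(\OO_{L,\qq}+\qq\OO_{K,\qq})^\times$, because norms from this group are squares. Therefore $K_V\subseteq K[\cc]$.

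Let $z=\Tr_{K[\cc]/K_V}\,y_\cc$. By hypothesis,
\[
A(K_V)\otimes\Q=\bigoplus_{\chi\in V}A^\chi(K)\otimes\Q=A(K)\otimes\Q.
\]
So $\sigma z-z$ is torsion for every $\sigma\in\Gal(K_V/K)$. By \eqref{e:C3}, and since $[K_V:L]$ is a power of $2$, the integer $m'=\#A(K_V)_\tors$ is odd. We have $m'z\in A(K)$, and thus
\[
m'\Tr_{K[\cc]/K}\,y_\cc=2^tm'z\in2^tA(K).
\]
By Lemma~\ref{l:norm}, the odd multiple $mm'y_K$ is divisible by $2^t$ in $A(K)/A(K)_\tors$. Hence so is $y_K$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:twists}]
The group $A(K)$ is finitely generated and $y_K$ has infinite order. So the dimension of a subspace $V$ as in Lemma~\ref{l:divisible} is bounded. Choose $V$ of the largest dimension. Then every coset $\chi V$ in $\calG$ contains a character $\chi'$ with $A^{\chi'}(K)$ infinite. If $\chi\in V$ we take $\chi'=1$, and otherwise this follows from the choice of $V$. Finally, if $A^{\chi'}(K)$ is infinite then so is $E^{\tau\chi'}(L)$ or $E^{\tau'\chi'}(L)$. Take $\Psi=\tau V\cup\tau'V$.
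\end{proof}

\begin{corollary}\label{c:count}
For arbitrarily large $Y$, there are $\gg Y(\log Y)^{-2/5}$ quadratic characters $\chi$ of $L$ whose conductor has norm at most $Y$ and for which $E^\chi(L)$ is infinite.
\end{corollary}

\begin{proof}
Let $r(Y)$ be the number of squarefree products $\cc$ of primes of $\calQ$ with $\norm\cc\le Y$. As $s\to1^+$,
\[
\sum_\cc\norm\cc^{-s}=\prod_{\qq\in\calQ}(1+\norm\qq^{-s})=(s-1)^{-2/3+o(1)}.
\]
If we had $r(Y)\le Y(\log Y)^{-2/5}$ for all large $Y$, partial summation would bound this sum by $O((s-1)^{-3/5})$. So $r(Y)>Y(\log Y)^{-2/5}$ for arbitrarily large $Y$.

The ideals $\cc$ form a group under multiplication modulo squares. Those whose ray class modulo $4$ is a square form a subgroup of finite index. For $\cc$ in this subgroup we can write $\cc\mathfrak a^2=(\alpha)$ with $\alpha\equiv1\pmod 4$, and the character of $L(\sqrt\alpha)/L$ has finite conductor $\cc$. Using a fixed set of coset representatives, we find $\gg r(Y)$ elements of $\calG$ whose conductor has norm $\ll Y$. Now apply Proposition~\ref{p:twists}, and rescale $Y$ by a constant.
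\end{proof}

\section{On the Density of a Set of Cubic Forms}\label{s:cubic}

We identify a binary cubic form $f=\sum_{j=0}^3a_jX^{3-j}Y^j$ with its vector of coefficients. Each isogeny $\theta\in\{\phi,\hat\phi\}$ acts on $x$-coordinates by a rational function of degree $3$. Write it as $g_\theta(X,Y)/h_\theta(X,Y)$, with coprime cubic forms over $\Q$.

\begin{definition}
For a field $F$ of characteristic zero, let $\calS(F)\subset F^4$ be the set of forms
\[
\lambda\cdot(g_\theta-xh_\theta)\circ\gamma,\qquad \theta\in\{\phi,\hat\phi\},\quad x\in F,\quad\lambda\in F^\times,\quad\gamma\in\GL_2(F).
\]
For $\pi\in F$ put $f_\pi=X^3-\pi Y^3$.
\end{definition}

The set $\calS(F)$ is Diophantine, by equations which do not depend on $F$. The relation between cubic forms and $3$-isogeny descent in a family of quadratic twists is well known; see \cite{BKLS}. We first record the local restriction satisfied by $\calS(F)$.

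\begin{lemma}\label{l:sound}
Let $F$ be algebraic over $\Q$, and let $v$ be a valuation of $F$ not above $3$ or $37$. Suppose that $\pi\in F^\times$, $v(\pi)>0$ and $v(\pi)\notin3v(F^\times)$. If $b=(b_0,\dots,b_3)\in F^4$ is nonzero, $a\in F$, and $b+af_\pi\in\calS(F)$, then
\[
v(a)\ge\min_jv(b_j)-v(\pi).
\]
\end{lemma}

\begin{proof}
Extend $v$ to $\overline\Q$. Write $f=b+af_\pi$ in terms of $\theta,x,\lambda,\gamma$, and let $F_1\subseteq F$ be a number field over which these are defined. Choose a point $Q$ with $x(Q)=x$ on the target of $\theta$, and a point $R$ with $\theta(R)=Q$. We have $[F_1(Q):F_1]\le2$. The extension $F_1(R)/F_1(Q)$ is unramified at $v$, because the reduction is good and $v\nmid3$ \cite[Proposition VIII.1.5]{Sil}. Since $x(R)$ is a root of $g_\theta-xh_\theta$, the form $f$ has a root in $\mathbb P^1(F_1(R))$, and $2v(F_1(R)^\times)\subseteq v(F^\times)$.

Suppose the inequality fails. Then $v(b_j/a)>v(\pi)$ for all $j$. The Newton polygon of $f/a$ shows that all three roots of $f(X,1)$ have valuation $v(\pi)/3$. Thus $2v(\pi)\in3v(F^\times)$, and so $v(\pi)\in3v(F^\times)$, a contradiction.
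\end{proof}

In the rest of this section we show that $\calS(L)$ is large. An irreducible cubic form over $L$ {\em belongs to} a cubic extension $M/L$ if it has a root in $M$. Call $M$ {\em soluble} if all the forms belonging to $M$ are in $\calS(L)$. It is enough that one of them is. Indeed, if $\alpha$ and $\beta$ both generate $M$, then a linear relation among $1,\alpha,\beta,\alpha\beta$ shows that they differ by an element of $\GL_2(L)$. Let $\dd_{M/L}$ be the relative discriminant.

\begin{lemma}\label{l:fields}
For arbitrarily large $Y$ there are $\gg Y(\log Y)^{-2/5}$ isomorphism classes of soluble cubic extensions $M/L$ with $\norm\dd_{M/L}\le Y$.
\end{lemma}

\begin{proof}
Suppose that $E^\chi(L)$ is infinite. It contains a point of infinite order which is not divisible by $3=\hat\phi\phi$. So for one of the two isogenies, say $\theta\colon E_1\to E_2$, there is a point $Q\in E_2^\chi(L)$ of infinite order outside $\theta(E_1^\chi(L))$. The three preimages of $Q$ are then conjugate over $L$, and one of them generates a cubic extension $M$. They have distinct $x$-coordinates because $2Q\ne O$. Under the identification of $E_j^\chi$ with $E_j$ over $\overline L$, the function $x$ is still defined over $L$. Hence $g_\theta-x(Q)h_\theta$ belongs to $M$, and $M$ is soluble.

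Let $\qq\nmid2\cdot3\cdot37$ be a prime of $L$. As in the last proof, the kernel of $\chi$ in an inertia group at $\qq$ acts trivially on $\theta^{-1}(Q)$. So $\qq$ divides $\dd_{M/L}$ at most once, and only if $\chi$ is ramified at $\qq$. The exponents of the remaining primes in $\dd_{M/L}$ are bounded in terms of $L$. Thus $\norm\dd_{M/L}$ is at most a constant times the norm of the conductor of $\chi$.

The sign of the Galois action on $\theta^{-1}(Q)$ is the character by which Galois acts on the kernel of $\theta$ in $E_1^\chi$. So $M$ and $\theta$ determine $\chi$. The lemma now follows from Corollary~\ref{c:count}.
\end{proof}

For positive real numbers $Z,s,C$ define the box
\[
B(Z,s,C)=\{(a_0,\dots,a_3)\in\OO_L^4:\|a_j\|\le CZs^{2j-3}\text{ for }0\le j\le3\}.
\]

\begin{lemma}\label{l:reduction}
There is a constant $C_1=C_1(L)$ with the following property. If $M/L$ is cubic and $\norm\dd_{M/L}\le Z^{4n}$, then for some $s\in\{1,2,4,8,\dots\}$ the box $B(Z,s,C_1)$ contains a form belonging to $M$.
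\end{lemma}

\begin{proof}
Put $D=\norm\dd_{M/L}$. The elements of $\OO_M$ with trace zero to $L$ form a lattice of rank $2n$ and covolume $\ll D^{1/2}$. Let $\omega_1$ be a nonzero element of this lattice with $\lambda_1=\|\omega_1\|$ minimal. Let $\omega_2$ be an element outside $L\omega_1$ with $\lambda_2=\|\omega_2\|$ minimal. The first $n$ successive minima are at least $\lambda_1$ and the others are at least $\lambda_2$. By Minkowski's second theorem, $(\lambda_1\lambda_2)^n\ll D^{1/2}$.

For a real place $\sigma$ of $L$, let $D_\sigma$ be the absolute value of the determinant of $1,\omega_1,\omega_2$ under the three embeddings of $M$ above $\sigma$. Let $m$ be the index of $\OO_L+\OO_L\omega_1+\OO_L\omega_2$ in $\OO_M$. Then
\[
D_\sigma\ll\lambda_1\lambda_2,\qquad\prod_\sigma D_\sigma=mD^{1/2}\gg m(\lambda_1\lambda_2)^n.
\]
It follows that $m\ll1$, and that $D_\sigma\gg\lambda_1\lambda_2$ for each $\sigma$.

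Define a cubic form $f$ over $L$ by
\[
m\,(1\wedge\omega\wedge\omega^2)=f(X,Y)\,(1\wedge\omega_1\wedge\omega_2),\qquad\omega=X\omega_1+Y\omega_2.
\]
Its coefficients $a_j$ are in $\OO_L$. It has no root in $\mathbb P^1(L)$, since $1,\omega,\omega^2$ are independent for $\omega\in M$ outside $L$. By Vandermonde's formula, $f$ is a constant times the product of the three differences of the conjugates of $\omega$. The root of the factor $\omega^{(2)}-\omega^{(3)}$ is fixed by the stabilizer of the first embedding of $M$, so $f$ belongs to $M$. The same formula gives
\[
|\sigma a_j|\ll\lambda_1^{3-j}\lambda_2^j/D_\sigma\ll(\lambda_1\lambda_2)^{1/2}\bigl(\sqrt{\lambda_2/\lambda_1}\,\bigr)^{2j-3}.
\]
Here $(\lambda_1\lambda_2)^{1/2}\ll Z$. Let $s$ be the largest power of $2$ not exceeding $\sqrt{\lambda_2/\lambda_1}$.
\end{proof}

\begin{proposition}\label{p:line}
Fix $\pi\in\OO_L$. For arbitrarily large integers $H$ there is a nonzero $b\in\OO_L^4$ such that $\|b_j\|\le H(\log H)^3$ for all $j$, and
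\[
\#\{a\in\{1,\dots,H\}^n\subset\OO_L: b+af_\pi\in\calS(L)\}\gg H^n(\log H)^{-2/5}.
\]
\end{proposition}

\begin{proof}
Take a large $Y=Z^{4n}$ as in Lemma~\ref{l:fields}, and put $\delta=(\log Z)^{-2/5}$. The sum of $1/s$ over the powers of $2$ converges. So there is an $s$ such that $\gg\delta Z^{4n}/s$ soluble fields have a form in $B(Z,s,C_1)$. Such a form $f$ has $a_0\ne0$, so $Zs^{-3}\gg1$. Consequently
\begin{equation}\label{e:box}
\#B(Z,s,C)\ll Z^{4n}\qquad\text{for each fixed }C.
\end{equation}

For $u\in\OO_L$ with $\|u\|\le s^2$, the forms $f(X+uY,Y)$ belong to the same field as $f$ and lie in $B(Z,s,C_2)$, for a constant $C_2$. They are distinct, because their second coefficients are $a_1+3ua_0$. There are $\gg s^{2n}\ge s^2$ of them. Hence
\[
\#\bigl(\calS(L)\cap B(Z,s,C_2)\bigr)\gg\delta sZ^{4n}\ge\delta Z^{4n}.
\]
Comparing with \eqref{e:box}, we get $s\ll\delta^{-1}$.

Put $H=\lfloor Zs^{-3}\rfloor$, so that $\log H\sim\log Z$. There are $\gg\delta Z^{4n}H^n$ pairs $(f,a)$ with $f\in\calS(L)\cap B(Z,s,C_2)$ and $a\in\{1,\dots,H\}^n$. For each pair, $b=f-af_\pi$ lies in $B(Z,s,C_3)$, for a constant $C_3$. At most $H^n$ pairs give $b=0$. By \eqref{e:box}, some nonzero $b$ arises from $\gg\delta H^n$ pairs. Finally, $\|b_j\|\ll Zs^3\ll Hs^6\ll H(\log H)^{12/5}$.
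\end{proof}

\section{Sums of Difference Sets}\label{s:sums}

The following lemma is a variant of Bogolyubov's Fourier argument for fourfold sumsets. Dilating two of the summands replaces his Bohr set by a lattice. We write $|y|$ for the maximum norm on $\R^n$.

\begin{lemma}\label{l:sums}
There is a constant $C(n)$ with the following property. Let $\mathcal A\subseteq\{1,\dots,H\}^n$ have at least $\delta H^n$ elements, where $\delta>0$. Let $T$ be an integer with $C(n)\delta^{-2}\le T\le H$. Then there is an integer $\xi$, $1\le\xi\le T$, such that every $y\in T!\,\Z^n$ with $|y|\le H/(12nT)$ can be written as
\[
y=a_1-a_2+\xi(a_3-a_4),\qquad a_1,\dots,a_4\in\mathcal A.
\]
\end{lemma}

\begin{proof}
Let $J=\lfloor H/T\rfloor\ge H/(2T)$. Cover $\{1,\dots,H\}^n$ by at most $(2H/J)^n$ translates of $\{1,\dots,J\}^n$. One of them meets $\mathcal A$ in a set $\mathcal A'$ with at least $2^{-n}\delta J^n$ elements. Let $\mathrm e$ be the standard character of $\R/\Z$. For $\alpha\in(\R/\Z)^n$, let $S(\alpha)$ and $S'(\alpha)$ be the averages of $\mathrm e(a\cdot\alpha)$ over $\mathcal A$ and over $\mathcal A'$. Consider the measures
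\[
d\mu_\xi=|S(\alpha)|^2\,|S'(\xi\alpha)|^2\,d\alpha.
\]
The integral of $\mathrm e(-y\cdot\alpha)$ against $\mu_\xi$ is the probability that $a_1-a_2+\xi(a_3-a_4)=y$, for independent uniform $a_1,a_2\in\mathcal A$ and $a_3,a_4\in\mathcal A'$. For $1\le\xi\le T$ the vector $a_1+\xi a_3$ takes at most $(2H)^n$ values. By the Cauchy--Schwarz inequality, the total mass of $\mu_\xi$ is therefore at least $(2H)^{-n}$.

Call $\alpha$ {\em major} if $d\alpha$ is within distance $1/J$ of $\Z^n$ for some integer $d$ with $1\le d\le T$. Call it {\em minor} otherwise. If $\alpha$ is minor, the points $\alpha,2\alpha,\dots,T\alpha$ are $1/J$-separated. The large sieve inequality in $n$ variables \cite{Hux} then gives
\[
\sum_{\xi=1}^T|S'(\xi\alpha)|^2\ll_n\frac{J^n}{\#\mathcal A'}\ll_n\delta^{-1}.
\]
Also $\int|S|^2\,d\alpha=1/\#\mathcal A\le\delta^{-1}H^{-n}$. So for some $\xi$ the minor points have $\mu_\xi$-measure $\ll_n\delta^{-2}T^{-1}H^{-n}$. If $C(n)$ is large enough, this is at most a quarter of the total mass.

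Now let $y$ be as in the statement, and let $\alpha$ be major, with $d$ as above. Since $y/d\in\Z^n$, the number $y\cdot\alpha=(y/d)\cdot d\alpha$ is within $n|y|/J\le1/6$ of an integer. Hence $\mathrm e(-y\cdot\alpha)$ has real part at least $1/2$. As $\frac12\cdot\frac34>\frac14$, the integral of $\mathrm e(-y\cdot\alpha)$ against $\mu_\xi$ is positive.
\end{proof}

\section{Constructing Diophantine Sets Bounded at a Prime}\label{s:bounded}

Let $k\subseteq F\subseteq\Qab$. For arbitrary $\pi,p\in F$ we define the following subsets of $F$. All denominators are required to be nonzero.
\begin{itemize}
\item $\calH$ is the set of values on $F$ of $h(t)=t/(1+\pi t^3)$. (This function is a relative of the Kochen operator.)
\item For $b\in F^4$, $\Lambda(b)$ is the set of elements
\[
\frac{a_1-a_2+\xi(a_3-a_4)}{1+\pi\xi^3},
\]
where $\xi,a_1,\dots,a_4\in F$ and $b+a_jf_\pi\in\calS(F)$ for $1\le j\le4$.
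\item $\Phi$ is the set of $y\in F$ for which there are a nonzero $b\in F^4$ and $e_0,\dots,e_3\in\Lambda(b)$ with
\[
y(b_j+\pi^3e_j)\in\Lambda(b)\qquad(0\le j\le3).
\]
\item $\Omega=\{x_1x_2+x_3+x_4+x_5+y:\ x_1,\dots,x_5\in\calH,\ y\in\Phi\}$.
\item $\displaystyle I(\pi,p)=\Bigl\{x+p^2\,\frac{u_1+iu_2}{1+p^3u_3}:\ x\in\calH,\ u_1,u_2,u_3\in\Omega\Bigr\}$.
\end{itemize}
The set $I(\pi,p)$ is Diophantine, by one system of equations with parameters $\pi$ and $p$. We will show that it is the set in Theorem~\ref{t:local}. For the rest of this section, $p\ne3,37$ is a prime and $\pi$ is adapted to $p$. Then $\pi$ is not a cube in $F$, so $1+\pi t^3\neq0$ for all $t\in F$.

\begin{lemma}\label{l:bound}
Let $v$ be a valuation of $F$ above $p$. Then $v(x)>-v(\pi)/3$ for all $x\in\calH$, and $v(u)\ge-2v(\pi)$ for all $u\in\Omega$.
\end{lemma}

\begin{proof}
For $t\in F$ we have $v(\pi t^3)\ne0$, so $v(1+\pi t^3)=\min(0,v(\pi t^3))\le0$. If $v(\pi t^3)>0$, then $v(h(t))=v(t)>-v(\pi)/3$. Otherwise $v(h(t))=-v(\pi)-2v(t)>-v(\pi)/3$. This proves the first claim.

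Let $b\ne0$ and $m=\min_jv(b_j)$. An element of $\Lambda(b)$ has the form
\[
\frac{a_1-a_2}{1+\pi\xi^3}+h(\xi)(a_3-a_4),
\]
where $v(a_j)\ge m-v(\pi)$ by Lemma~\ref{l:sound}. So its valuation is at least $m-2v(\pi)$. Now let $y\in\Phi$, with witnesses $b$ and $e_j$, and choose $j$ with $v(b_j)=m$. Then $v(\pi^3e_j)>m$, so $v(b_j+\pi^3e_j)=m$. Hence $v(y)\ge-2v(\pi)$. The second claim follows.
\end{proof}

For the opposite inclusion we need a fact about residue fields. The character sum argument is that of S\'ark\"ozy \cite{Sar}.

\begin{lemma}\label{l:residue}
Let $\F$ be a field with $r$ elements, $100\le r<\infty$, and let $\pi\in\F$. Every $c\in\F$ has the form $h(t_1)h(t_2)+h(t_3)+h(t_4)$ with $t_j\in\F$ and $1+\pi t_j^3\ne0$.
\end{lemma}

\begin{proof}
Let $D$ be the set of finite values of $h$ on $\F$. Each value is taken at most three times, so $\#D\ge(r-3)/3>r^{3/4}$. For a nontrivial additive character $\psi$, the Cauchy--Schwarz inequality gives $|\sum_{x_1,x_2\in D}\psi(x_1x_2)|\le\sqrt r\,\#D$. By orthogonality and Parseval's identity, the number of solutions of $x_1x_2+x_3+x_4=c$ in $D^4$ differs from $(\#D)^4/r$ by at most $\sqrt r\,(\#D)^2$. So it is positive.
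\end{proof}

\begin{proposition}\label{p:complete}
The set $\Omega$ contains $\OO_{F^+}$.
\end{proposition}

\begin{proof}
Fix $c\in\OO_{F^+}$ and let $L=k^+(\pi,c)\subseteq F^+$. Take $H$ and $b$ from Proposition~\ref{p:line}, with $H$ as large as the estimates below require. Put
\[
T=\lceil(\log H)^{5/6}\rceil,\qquad q=T!\,.
\]
Then $q=H^{o(1)}$, while $q$ exceeds any fixed power of $\log H$. Also $\pi$ divides $q$ in $\OO_L$.

{\it Step 1: Elements of $\Lambda(b)$.} We claim that
\begin{equation}\label{e:Lambda}
\{e\in q\OO_L:\|e\|\le H(\log H)^{-4}\}\subseteq\Lambda(b).
\end{equation}
The set counted in Proposition~\ref{p:line} has density $\delta\gg(\log H)^{-2/5}$. Since $4/5<5/6$, Lemma~\ref{l:sums} applies to it and provides an integer $\xi\le T$. If $e$ is in the left side of \eqref{e:Lambda}, then $(1+\pi\xi^3)e\in q\OO_L$ has coordinates $\ll T^3H(\log H)^{-4}=o(H/T)$. So $(1+\pi\xi^3)e=a_1-a_2+\xi(a_3-a_4)$ with $b+a_jf_\pi\in\calS(L)\subseteq\calS(F)$. This proves the claim.

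{\it Step 2: Approximation of $c$.} We will use the fact that each class modulo $q\OO_L$ has a representative within $O(q)$ of any given point of $L\otimes\R$.

By Lemma~\ref{l:residue} and the Chinese Remainder Theorem, there are $t_1,\dots,t_4\in\OO_L$ such that each $1+\pi t_j^3$ is prime to $q$ and
\[
c'=c-h(t_1)h(t_2)-h(t_3)-h(t_4)
\]
vanishes modulo every prime of $L$ dividing $q$. Only the classes of the $t_j$ modulo $q$ matter here. So we may assume that all their conjugates lie between $q$ and $O(q)$. Then $\|h(t_j)\|\ll q^{-2}$.

Modulo each prime dividing $q$, the polynomial $t-c'(1+\pi t^3)$ has the simple root $0$. By Hensel's Lemma there is a class $t$ modulo $q$ such that $1+\pi t^3$ is prime to $q$ and $h(t)\equiv c'\pmod q$.

For each real place $\sigma$ of $L$, the polynomial $z-\sigma(c)(1+\sigma(\pi)z^3)$ has odd degree, so it has a real root $z_\sigma$. Necessarily $1+\sigma(\pi)z_\sigma^3\ne0$. The numbers $z_\sigma$ do not depend on $H$. Put $w_0=1+q^2$. Choose $t\in\OO_L$ in the class found above with $|\sigma(t)-w_0z_\sigma|\ll q$ for all $\sigma$, and let $t_5=t/w_0$. Then $t_5\equiv t\pmod q$ and $|\sigma(t_5)-z_\sigma|\ll1/q$. In particular $\|h(t_5)-c\|\ll1/q$. Set
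\[
y=c'-h(t_5).
\]
It suffices to show that $y\in\Phi$. Let $w$ be the absolute value of the norm to $\Q$ of $(w_0^3+\pi t^3)\prod_{j=1}^4(1+\pi t_j^3)$. By construction,
\begin{equation}\label{e:y}
\gcd(w,q)=1,\qquad w\ll q^{18n}=H^{o(1)},\qquad wy\in q\OO_L,\qquad\|y\|\ll1/q.
\end{equation}

{\it Step 3: Witnesses for $y$.} The element $\pi^3q$ is invertible modulo $w$. So there are $e_j\in q\OO_L$ with $\|e_j\|\ll qw$ and $b_j+\pi^3e_j\in w\OO_L$. By \eqref{e:Lambda}, $e_j\in\Lambda(b)$. By \eqref{e:y}, the element $y(b_j+\pi^3e_j)$ lies in $q\OO_L$, and
\[
\|y(b_j+\pi^3e_j)\|\ll H(\log H)^3/q=o\bigl(H(\log H)^{-4}\bigr).
\]
So this element is also in $\Lambda(b)$. Hence $y\in\Phi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:local}]
Let $I$ be the set in the statement. We show that $I(\pi,p)=I$. Let $v$ lie above $p$. By Lemma~\ref{l:bound} and the inequality $v(\pi)\le v(p)$, we have $v(1+p^3u_3)=0$ and $v(p^2(u_1+iu_2))\ge0$ for $u_j\in\Omega$. The bound for $\calH$ in the same lemma now gives $I(\pi,p)\subseteq I$.

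Conversely, let $c\in I$. In each completion of $\Q(\pi,c)$ above $p$, Hensel's Lemma gives a solution of $z=1+\pi c^3z^3$, and then $h(cz)=c$. By weak approximation there is a $t\in\Q(\pi,c)$ with $c-h(t)=2p^2c'$ and $c'\in\OO_{F,(p)}$. The ring $\OO_{F,(p)}$ is stable under complex conjugation, so $2c'=c_1+ic_2$ with real $c_1,c_2\in\OO_{F,(p)}$. Choose an integer $w\equiv1\pmod{p^3}$ such that $wc_1$ and $wc_2$ are algebraic integers. By Proposition~\ref{p:complete}, the elements $u_1=wc_1$, $u_2=wc_2$ and $u_3=(w-1)/p^3$ are in $\Omega$. They show that $c\in I(\pi,p)$.
\end{proof}

\section{Defining the Integers}\label{s:integers}

Until the last step of the proof we continue to assume that $k\subseteq F\subseteq\Qab$. Note that $111=3\cdot37$. Let $\overline\Z$ be the ring of all algebraic integers.

\subsection{A definable ring with two primes inverted}

\begin{proposition}\label{p:W}
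There is a definable subring $W$ of $F$ with $\OO_F\subseteq W\subseteq\OO_F[1/111]$.
\end{proposition}

\begin{proof}
For arbitrary $\pi,p\in F$, let $R(\pi,p)=\{c\in F:cI(\pi,p)\subseteq I(\pi,p)\}$. Call the pair $(\pi,p)$ {\em admissible} if $R=R(\pi,p)$ is a subring of $F$ and
\begin{equation}\label{e:prufer}
\forall x\in F^\times\ \ \exists r\in R:\qquad rx\in R\quad\text{and}\quad(1-r)/x\in R.
\end{equation}
This is a first-order condition on the pair. So the intersection $W$ of the rings $R(\pi,p)$ over all admissible pairs is a definable ring.

If $R$ satisfies \eqref{e:prufer}, then its localization at any maximal ideal contains $x$ or $1/x$ for each $x\in F^\times$, since $r$ or $1-r$ is a unit there. Thus $R$ is an intersection of valuation rings of $F$, and it contains $\OO_F$. Hence $\OO_F\subseteq W$.

Let $p\nmid111$ be a prime, and let $\pi$ be adapted to $p$ (Lemma~\ref{l:adapted}). By Theorem~\ref{t:local}, $I(\pi,p)$ is an $\OO_{F,(p)}$-module which contains $1$, and each valuation above $p$ is bounded below on it. It contains all the powers of any element of $R(\pi,p)$. Therefore $R(\pi,p)=\OO_{F,(p)}$.

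This ring satisfies \eqref{e:prufer}. Indeed its intersection with $\Q(x)$ is a principal ideal domain. So we can write $x=a/b$ with $\alpha a+\beta b=1$ in that domain, and take $r=\beta b$. Hence $W\subseteq\OO_{F,(p)}$ for every prime $p\nmid111$.
\end{proof}

\subsection{A Pell equation}

Choose a totally positive $d\in\OO_{k^+}$ of order exactly $1$ at each prime of $k^+$ dividing $111$. For $\ell=3$ and $\ell=37$, the ramification index of $k^+$ at $\ell$ is $\ell-1$. In any larger abelian number field it is $\ell-1$ times a power of $\ell$. So $d$ has odd order at the primes dividing $111$ in every such field. It follows that $\sqrt d\notin\Qab$, and that each valuation of $F$ above $3$ or $37$ has a unique extension to $F(\sqrt d)$.

For a ring $R$ with $\OO_{k^+}\subseteq R\subseteq W$, define the multiplicative group
\[
G(R)=\{a+b\sqrt d:\ a,b\in R,\ a^2-db^2=1\}.
\]
We represent elements of $F(\sqrt d)$ by pairs of elements of $F$. By Dirichlet's Unit Theorem for the totally real extension $k^+(\sqrt d)/k^+$, the group $G(\OO_{k^+})$ contains an element $\varepsilon$ of infinite order. For every integer $m\ge1$, some positive even power of $\varepsilon$ is congruent to $1$ modulo $m$.

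\begin{lemma}\label{l:real}
Every $u\in G(W)$ is an algebraic unit, and $u^2$ is totally real.
\end{lemma}

\begin{proof}
Both $u$ and $u^{-1}$ are integral away from $111$. They are conjugate over $F$, so they have the same value at each valuation above $111$, and this value is $0$. Thus $u$ is a unit.

The field $F(\sqrt d)$ is obtained from the totally real field $F^+(\sqrt d)$ by adjoining $i$. So all the conjugates of $\zeta=u/\bar u$ have absolute value $1$, and $\zeta$ is a root of unity by Kronecker's Theorem. Hence $\zeta\in F(\sqrt d)\cap\Qab=F$. The norm of $\zeta$ from $F(\sqrt d)$ to $F$ is $1$, so $\zeta^2=1$. Therefore $u^2=\bar u^2$.
\end{proof}

In the next proof we use the ring attached to a group of units by Mazur, Rubin and Shlapentokh \cite{MRS24}.

\begin{lemma}\label{l:R}
There is a definable totally real ring $R$ with $\OO_{k^+}\subseteq R\subseteq W$.
\end{lemma}

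\begin{proof}
Let $G_0$ be the group of squares in $G(W)$. Let $R_0$ be the set of $x\in W$ such that for every $u\in G_0$ there is a $u'\in G_0$ with
\begin{equation}\label{e:cong}
u'-1\equiv x(u-1)\pmod{(u-1)^2W[\sqrt d]}.
\end{equation}
This set is definable and contains $1$. Multiplying or dividing two witnesses $u'$ shows that it is closed under addition and subtraction. Let $x,x'\in R_0$. If $u'$ is a witness for $(x,u)$ and $u''$ is a witness for $(x',u')$, then $u''$ is a witness for $(xx',u)$, because $u-1$ divides $u'-1$. So $R_0$ is a ring.

Let $x\in R_0$ and $m\ge1$. Choose $u\in G_0$ with $u\neq1$ and $u\equiv1\pmod m$. By \eqref{e:cong}, $x$ is congruent modulo $m\overline\Z[1/111]$ to $(u'-1)/(u-1)$, which is real by Lemma~\ref{l:real}. So $x-\bar x\in m\overline\Z[1/111]$ for all $m$, and $x=\bar x$. Thus $R_0\subseteq F^+$. Take $R=\sum_j\omega_jR_0$, where the $\omega_j$ form an integral basis of $k^+$.
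\end{proof}

From now on $G=G(R)$, with $R$ as in Lemma~\ref{l:R}. The following finiteness statement is proved by the method of Dvornicich and Zannier \cite{DZ}. We use two known theorems. By Loxton's Theorem \cite{Lox}, for each real $t$ there is an $r$ such that every algebraic integer $\alpha\in\Qab$ with $\|\alpha\|\le t$ is a sum of at most $r$ roots of unity. By Laurent's Theorem \cite{Lau}, the torsion points on a closed subvariety of an algebraic torus lie in finitely many torsion translates of subtori contained in that subvariety.

\begin{lemma}\label{l:finite}
For each real $t$, only finitely many $u=a+b\sqrt d\in G$ satisfy $\|a\|\le t$.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:real}, $\alpha=2a=u+u^{-1}$ and $\beta=2db=\sqrt d\,(u-u^{-1})$ are algebraic integers of $\Qab$. They satisfy $d\alpha^2-\beta^2=4d$, so $\|\alpha\|$ and $\|\beta\|$ are both bounded. By Loxton's Theorem, $(\alpha,\beta)$ comes from a torsion point on one of finitely many subvarieties of tori of the form
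\[
d(X_1+\dots+X_{r_1})^2-(Y_1+\dots+Y_{r_2})^2=4d.
\]
By Laurent's Theorem it is enough to show that $\alpha=\sum X_j$ and $\beta=\sum Y_j$ are constant on any torsion translate of a subtorus in such a variety.

On such a translate, $\alpha$ and $\beta$ are Laurent polynomials with coefficients in $\Qab$, and
\[
(\sqrt d\,\alpha+\beta)(\sqrt d\,\alpha-\beta)=4d.
\]
The first factor is a unit in a ring of Laurent polynomials, so it is a constant times a monomial. Since $\sqrt d\notin\Qab$, both $\alpha$ and $\beta$ are constant multiples of that monomial. The equation then forces the monomial to be $1$.
\end{proof}

The use of definable families of finite sets of totally real integers goes back to J.~Robinson \cite{Rob62}.

\begin{lemma}\label{l:coding}
There is a definable family of subsets of $G$ whose members are exactly the finite subsets of $G$. Consequently the relation
\[
u\in G,\qquad u\ne\pm1,\qquad u'\in u^{\Z}
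\]
on pairs $(u,u')$ is definable.
\end{lemma}

\begin{proof}
The fraction field $F_0$ of $R$ is definable and totally real. By Siegel's Theorem \cite{Sie}, an element of $F_0$ is totally nonnegative if and only if it is a sum of four squares in $F_0$. So the sets
\[
G_t=\{a+b\sqrt d\in G:t^2-a^2\text{ is totally nonnegative}\},\qquad t\in F_0,
\]
form a definable family. They are finite by Lemma~\ref{l:finite}, and every finite subset of $G$ lies in one of them. Consider the finite sets
\[
\{u\in G_t:m-u\text{ divides }\nu\text{ in }W[\sqrt d]\},\qquad t\in F_0,\quad m\in W,\quad\nu\in W[\sqrt d].
\]
We claim that every subset $D\subseteq G_t$ is of this form. For each $u\in G_t\setminus D$, choose a prime $\qq_u$ of degree one of the number field $\Q(G_t)$. We require these primes to have distinct residue characteristics, and to divide neither $111$ nor any difference of two distinct elements of $G_t$. Choose $m\in\Z$ with $m\equiv u\pmod{\qq_u}$ for all such $u$, and put $\nu=\prod_{u'\in D}(m-u')$. If $u\in D$, then $m-u$ divides $\nu$. If $u\in G_t\setminus D$, it does not, because $\qq_u$ divides $m-u$ and not $\nu$, and $W[\sqrt d]\subset\overline\Z[1/111]$. This proves the first statement.

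An element $u\ne\pm1$ of $G$ is real, so it has infinite order. Hence $u'$ is a nonnegative power of $u$ if and only if there is a finite set $D\subset G$ containing $u'$ such that every $z\in D$ satisfies $z=1$ or $z/u\in D$. Applying this to $u$ and to $u^{-1}$ proves the second statement.
\end{proof}

\subsection{The proof of Theorem~\ref{t:main}}
We proceed in three steps. In the first two we assume that $k\subseteq F$.

\begin{enumerate}
\item {\it The ring $\Z$ is definable.} Let $R_1$ be the set of $x\in W$ such that for every $u\in G\setminus\{\pm1\}$ there is a $u'\in u^\Z$ satisfying \eqref{e:cong}. By Lemma~\ref{l:coding} this set is definable. For $j\in\Z$ we have $u^j-1\equiv j(u-1)$ modulo $(u-1)^2$, so $\Z\subseteq R_1$.

Conversely, let $x\in R_1$ and $m\ge1$. Taking for $u$ a positive power of $\varepsilon$ congruent to $1$ modulo $m$, we see that $x$ is congruent to a rational integer modulo $m\overline\Z[1/111]$. So for each $\sigma\in\Gal(F/\Q)$, the element $\sigma x-x$ lies in $m\overline\Z[1/111]$ for every $m$, and it is zero. Thus $\Z\subseteq R_1\subseteq\Q$. Taking quotients of elements of $R_1$ defines $\Q$, and $\Z$ is definable in $\Q$ by \cite{Rob49}.

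\item {\it The ring $\OO_F$ is definable.} We claim that $x\in W$ is an algebraic integer if and only if there is a monic $g\in\Z[X]$ such that $m-x$ divides $g(m)$ in $W$ for every $m\in\Z$. If $x$ is integral, its minimal polynomial will do. Conversely, given such a $g$, the element $m-x$ divides $g(x)$ in $W$ for every $m$. All but finitely many primes of degree one of $\Q(x)$ divide some $m-x$. So $g(x)$ is divisible by infinitely many primes, and $g(x)=0$.

Monic polynomials over $\Z$ can be coded by integers so that evaluation is a computable function, and hence is definable in $\Z$. By step (1), the condition in the claim is therefore first-order.

\item {\it The general case.} Let $F\subseteq\Qab$ be arbitrary, and let $F'=Fk$. A basis of the finite extension $F'/F$ gives an interpretation of $F'$ in $F$, with parameters, in which the inclusion $F\to F'$ is definable. By steps (1) and (2) for $F'$, the sets $\Z$ and $\OO_F=F\cap\OO_{F'}$ are definable in $F$ with finitely many parameters.

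Write these parameters as polynomials over $\Q$ in one element $\alpha\in F$. Since $F/\Q$ is Galois, every root of the minimal polynomial of $\alpha$ is the image of $\alpha$ under an automorphism of $F$. Automorphisms preserve $\Z$ and $\OO_F$, so every such root gives the same two sets. Quantifying over the roots removes the parameters.
\end{enumerate}

Since $\Z$ is definable in $F$ without parameters and the first-order theory of $\Z$ is undecidable, the first-order theory of $F$ is undecidable. \qed

\begin{thebibliography}{99}

\bibitem{BB1} M.~Bhargava and A.~Burungale, \emph{A Diophantine definition of $\Z$ in $\Q$}, arXiv:2611.16130 (2026).

\bibitem{BB2} M.~Bhargava and A.~Burungale, \emph{Hilbert's tenth problem over totally real number fields}, arXiv:2612.08971 (2026).

\bibitem{BKLS} M.~Bhargava, Z.~Klagsbrun, R.~Lemke Oliver and A.~Shnidman, \emph{$3$-isogeny Selmer groups and ranks of abelian varieties in quadratic twist families over a number field}, Duke Math. J. \textbf{168} (2019).

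\bibitem{DZ} R.~Dvornicich and U.~Zannier, \emph{Cyclotomic Diophantine problems (Hilbert irreducibility and invariant sets for polynomial maps)}, Duke Math. J. \textbf{139} (2007).

\bibitem{EES} K.~Eisentr\"ager, G.~Everest and A.~Shlapentokh, \emph{Hilbert's Tenth Problem and Mazur's Conjectures in complementary subrings of number fields}, Math. Res. Lett. \textbf{18} (2011).

\bibitem{FH} S.~Friedberg and J.~Hoffstein, \emph{Nonvanishing theorems for automorphic $L$-functions on $\GL(2)$}, Ann. of Math. (2) \textbf{142} (1995).

\bibitem{Fuk} K.~Fukuzaki, \emph{Definability of the ring of integers in some infinite algebraic extensions of the rationals}, Math. Log. Q. \textbf{58} (2012).

\bibitem{Hux} M.~N. Huxley, \emph{The large sieve inequality for algebraic number fields}, Mathematika \textbf{15} (1968).

\bibitem{Koe} J.~Koenigsmann, \emph{Undecidability in number theory}, in Model Theory in Algebra, Analysis and Arithmetic, Lecture Notes in Math. 2111, Springer, 2014; arXiv:1309.0441.

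\bibitem{KL} D.~Kriz and C.~Li, \emph{Goldfeld's conjecture and congruences between Heegner points}, Forum Math. Sigma \textbf{7} (2019).

\bibitem{KN} D.~Kriz and A.~C. Nordentoft, \emph{Horizontal $p$-adic $L$-functions}, preprint (2023).

\bibitem{Lan} R.~P. Langlands, \emph{Base Change for $\GL(2)$}, Ann. of Math. Stud. 96, Princeton University Press, 1980.

\bibitem{Lau} M.~Laurent, \emph{\'Equations diophantiennes exponentielles}, Invent. Math. \textbf{78} (1984).

\bibitem{Lox} J.~H. Loxton, \emph{On the maximum modulus of cyclotomic integers}, Acta Arith. \textbf{22} (1972).

\bibitem{MRS24} B.~Mazur, K.~Rubin and A.~Shlapentokh, \emph{Defining $\Z$ using unit groups}, Acta Arith. \textbf{214} (2024).

\bibitem{MRS26} B.~Mazur, K.~Rubin and A.~Shlapentokh, \emph{The first-order theory of the ring of integers of any abelian extension of $\Q$ is undecidable}, arXiv:2611.19103 (2026).

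\bibitem{OAI} OpenAI, \emph{Hilbert's tenth problem over the rational numbers}, preprint (2026).

\bibitem{Phe} T.~Pheidas, \emph{An effort to prove that the existential theory of $\Q$ is undecidable}, in Hilbert's Tenth Problem: Relations with Arithmetic and Algebraic Geometry, Contemp. Math. 270, Amer. Math. Soc., 2000.

\bibitem{Poo} B.~Poonen, \emph{Hilbert's Tenth Problem and Mazur's Conjecture for large subrings of $\Q$}, J. Amer. Math. Soc. \textbf{16} (2003).

\bibitem{Rob49} J.~Robinson, \emph{Definability and decision problems in arithmetic}, J. Symbolic Logic \textbf{14} (1949).

\bibitem{Rob59} J.~Robinson, \emph{The undecidability of algebraic rings and fields}, Proc. Amer. Math. Soc. \textbf{10} (1959).

\bibitem{Rob62} J.~Robinson, \emph{On the decision problem for algebraic rings}, in Studies in Mathematical Analysis and Related Topics, Stanford University Press, 1962.

\bibitem{Sar} A.~S\'ark\"ozy, \emph{On sums and products of residues modulo $p$}, Acta Arith. \textbf{118} (2005).

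\bibitem{Shl} A.~Shlapentokh, \emph{First-order decidability and definability of integers in infinite algebraic extensions of the rational numbers}, Israel J. Math. \textbf{226} (2018).

\bibitem{Sie} C.~L. Siegel, \emph{Darstellung total positiver Zahlen durch Quadrate}, Math. Z. \textbf{11} (1921).

\bibitem{Sil} J.~H. Silverman, \emph{The Arithmetic of Elliptic Curves}, second ed., Grad. Texts in Math. 106, Springer, 2009.

\bibitem{Tia} Y.~Tian, \emph{Congruent numbers and Heegner points}, Camb. J. Math. \textbf{2} (2014).

\bibitem{Vid} C.~R. Videla, \emph{The undecidability of cyclotomic towers}, Proc. Amer. Math. Soc. \textbf{128} (2000).

\bibitem{Wil} A.~Wiles, \emph{Modular elliptic curves and Fermat's Last Theorem}, Ann. of Math. (2) \textbf{141} (1995).

\bibitem{YZZ} X.~Yuan, S.-W. Zhang and W.~Zhang, \emph{The Gross--Zagier Formula on Shimura Curves}, Ann. of Math. Stud. 184, Princeton University Press, 2013.

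\end{thebibliography}

\end{document}
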